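\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{\mathrm{id}}

\title{A Smooth Eliashberg--Thurston Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth cooriented confoliation of a closed oriented 3-manifold, other than the foliation of $S^2\times S^1$ by spheres, is a limit of contact structures in the $C^\infty$ topology. The theorem of Eliashberg and Thurston gives this in the $C^0$ topology. We also show that smooth codimension one foliations without holonomy are $C^\infty$ limits of fibrations over the circle.
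\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $M$ be a closed, connected, oriented 3-manifold. Smooth will mean $C^\infty$, and plane fields will be smooth and cooriented unless we say otherwise. A plane field $\xi=\ker\eta$ on $M$ is a \emph{foliation} if $\eta\wedge d\eta=0$, a \emph{positive contact structure} if $\eta\wedge d\eta>0$, and a \emph{positive confoliation} if $\eta\wedge d\eta\geq 0$. We call $\xi$ \emph{the foliation by spheres} if $(M,\xi)$ is diffeomorphic to $S^2\times S^1$ with the leaves $S^2\times\{t\}$.

A $C^1$ limit of positive contact structures is a positive confoliation. Eliashberg and Thurston \cite{ET} proved a converse with a loss of derivatives: every positive $C^2$ confoliation, other than the foliation by spheres, is a $C^0$ limit of positive contact structures. Their theorem is the main link between foliations and contact topology, see \cite{Mas} for a recent account. Bowden \cite{Bow} and Kazez and Roberts \cite{KR} extended it to foliations whose tangent planes are only continuous, and Vogel \cite{Vog} showed that the approximating contact structure is usually unique up to isotopy. In all these results the approximation is in the $C^0$ topology. The question whether a smooth foliation can be approximated together with its derivatives goes back to \cite{ET} and, as far as we know, has remained open. We answer it here.

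\subsection{Smooth approximation by contact structures}

\begin{thm}\label{main}
Every smooth positive confoliation of $M$, other than the foliation by spheres, is a limit of positive contact structures in the $C^\infty$ topology.
\end{thm}

The exception is necessary \cite{ET}, so Theorem \ref{main} identifies the $C^\infty$ closure of the space of positive contact structures. Reversing the orientation of $M$, we see that every smooth foliation other than the foliation by spheres is a $C^\infty$ limit of both positive and negative contact structures.

Smooth approximation was known when every point can be joined to the contact region by a path tangent to $\xi$ (Altschuler \cite{Alt}, Eliashberg and Thurston \cite{ET}), when every minimal set has non-trivial linear holonomy \cite{ET}, and in special families such as fibrations. The general argument of \cite{ET} loses derivatives in two places. The first is near compact leaves whose holonomy is tangent to the identity. There may be uncountably many such leaves, and the tangency may have infinite order. The second is for foliations without holonomy. These are homeomorphic, but in general not diffeomorphic, to foliations defined by closed 1-forms. The two cases need different arguments.

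\begin{rem}
The sequence in Theorem \ref{main} cannot always be replaced by a continuous path. Take $\ker(dz-\alpha\,dx-\beta\,dy)$ on $\mathbb T^3$ with $\alpha$ irrational. For a nearby contact structure, the lifted holonomies $f,g$ over the $x$-circle and the $y$-circle satisfy $g^{-1}fg>f$ everywhere or $g^{-1}fg<f$ everywhere. This forces the translation number of $f$ to be rational. Along a path of contact structures it is therefore constant, and cannot tend to $\alpha$. Such foliations are also among the exceptional cases of \cite{Vog}.
\end{rem}

\subsection{Foliations without holonomy}

The second case leads to two results which may be of interest on their own. The first holds in every dimension.

\begin{thm}\label{fibration}
Let $\mathcal F$ be a smooth cooriented codimension one foliation without holonomy on a closed connected manifold. Then $T\mathcal F$ is a $C^\infty$ limit of tangent hyperplane fields of fibrations over the circle.
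\end{thm}

The $C^0$ version is classical and rests on the work of Sacksteder \cite{Sac} and Tischler \cite{Tis}. The smooth version is a problem of small divisors, whose dynamical form is the following.

\begin{thm}\label{circle}
Let $f_1,\dots,f_d$ be commuting smooth orientation preserving diffeomorphisms of the circle, at least one of which has irrational rotation number. Then $(f_1,\dots,f_d)$ is a $C^\infty$ limit of $d$-tuples which are simultaneously smoothly conjugate to rotations.
\end{thm}

For $d=1$ this follows from the linearization theorem of Herman and Yoccoz \cite{Her,Yoc}, by moving the rotation number. For $d\geq2$ one has to do this while keeping the maps commuting. Fayad and Khanin \cite{FK} proved that no perturbation is needed when the rotation numbers are simultaneously Diophantine, and we use their theorem. Benhenda \cite{Ben} proved the approximation for $d=2$ when one rotation number lies in a certain residual set. Theorem \ref{circle} has no arithmetic condition beyond irrationality.

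Our proofs use arbitrarily many derivatives, so they leave the following open.

\begin{Question}
Let $2\leq r<\infty$. Is every positive $C^r$ confoliation, other than the foliation by spheres, a $C^r$ limit of positive contact structures?
\end{Question}

\section{Strategy and main technical steps}\label{strategy}

We start from the device used by Luzzatto, T\"ureli and War \cite{LTW} to prove a Frobenius theorem for continuous plane fields. Write a local frame of $\xi$ as
\begin{equation}\label{frame}
X=\partial_x+A\,\partial_z,\qquad Y=\partial_y+B\,\partial_z,\qquad [X,Y]=h\,\partial_z .
\end{equation}
Adding a multiple $V$ of $\partial_z$ to $Y$ changes the bracket by exactly $[X,V]$. Prescribing the new bracket is thus a linear equation along the orbits of $X$, and the size of $V$ depends only on the transport along these orbits. In \cite{LTW} this equation is solved in order to cancel the bracket. We solve it in order to create one. Along an arc it can only move non-integrability from one place to another, as in \cite{ET}. We will solve it around two closed curves which cross, and concentrate both right hand sides at the crossing. This gives an exact formula for the new bracket, and reduces the problem to an inequality for functions of one variable.

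We always orient coordinates so that positive confoliations have $h\geq0$. Let $\xi$ be a positive confoliation. A \emph{horizontal path} is a finite concatenation of orbit segments of smooth non-vanishing local vector fields tangent to $\xi$. Following \cite{ET}, let $\cL(\xi)$ be the closed set of points which cannot be joined by a horizontal path to the \emph{contact region} $\{\eta\wedge d\eta>0\}$.

If $p\in\cL(\xi)$, then $[X,Y]$ vanishes on the surface $(s,t)\mapsto e^{sX}e^{tY}(p)$, which is therefore tangent to $\xi$. Conversely, a horizontal path cannot leave a complete integral surface. So $\cL(\xi)$ is the union of the complete connected integral surfaces of $\xi$, which we call \emph{leaves}. A \emph{minimal set} is a minimal non-empty closed union of leaves. It is a compact leaf, or all of $M$, or \emph{exceptional}, that is, transversally a Cantor set. Transport along a loop in a leaf gives a germ of diffeomorphism of a transversal, whose derivative at the base point is the \emph{linear holonomy} of the loop. We use the following known facts.

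\begin{enumerate}
\item[(F1)] A positive confoliation with a spherical leaf is the foliation by spheres \cite[Chapter 1]{ET}.
\item[(F2)] Every exceptional minimal set contains a leaf with non-trivial linear holonomy. This is Sacksteder's theorem on pseudogroups \cite{Sac}, which applies to confoliations as well as to foliations \cite{ET}.
\item[(F3)] A foliation with all leaves dense either has no holonomy or has a leaf with non-trivial linear holonomy. This is due to Ghys, see \cite[Chapter 1]{ET} and also \cite{DKN}.
\item[(F4)] A smooth cooriented codimension one foliation without holonomy on a closed connected manifold lifts, on the universal cover, to the fibres of a smooth submersion onto $\R$. The fundamental group acts on $\R$ through a free abelian group which acts freely \cite{Nov,Sac}, \cite[Chapter 9]{CC}.
\end{enumerate}

Our aim is to make $\cL(\xi)$ empty, because of the following result of \cite{Alt,ET}. We recall its short proof in Section \ref{sec:pert}.

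\begin{prop}\label{transitive}
If $\cL(\xi)=\emptyset$, then $\xi$ is a $C^\infty$ limit of positive contact structures.
\end{prop}

We must destroy leaves without creating new ones.

\begin{defn}
A positive confoliation $\xi'$ is an \emph{improvement} of $\xi$ if $\xi'=\xi$ at every point of $\cL(\xi')$. A set $S\subset M$ can be \emph{removed} if there are improvements $\xi'$, arbitrarily $C^\infty$ close to $\xi$, with $\cL(\xi')\cap S=\emptyset$.
\end{defn}

Every leaf of an improvement is a leaf of $\xi$, and an improvement of an improvement is an improvement. In particular, a leaf of $\xi$ which meets the contact region of $\xi'$ is disjoint from $\cL(\xi')$. The next statement is essentially in \cite{ET}.

\begin{prop}\label{linear}
A leaf with non-trivial linear holonomy can be removed.
\end{prop}

Our main technical result deals with compact leaves, with no assumption on their holonomy.

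\begin{thm}\label{compact}
Let $\Sigma$ be a closed connected oriented surface of positive genus, and let $\Sigma\times(-1,1)$ be embedded in $M$ with the fibres $\{p\}\times(-1,1)$ transverse to $\xi$. Let $S\subset\Sigma\times(-1,1)$ be a compact union of leaves, each of which is a graph over $\Sigma$. Then $S$ can be removed.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} assuming the statements above and Theorem \ref{fibration}]
Suppose first that $\xi$ is not a foliation without holonomy with all leaves dense. By (F1)--(F3), every minimal set is a compact leaf of positive genus or contains a leaf with non-trivial linear holonomy. To each minimal set we associate an open set $W$ meeting it and a set $S$ such that
\begin{equation}\label{accumulate}
\text{the closure of every leaf which meets $W$ intersects $S$.}
\end{equation}
If there is a leaf with non-trivial linear holonomy, let $S$ be that leaf, and let $W$ be a small neighbourhood of a point on a loop with contracting linear holonomy.

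For a compact leaf $\Sigma=\Sigma\times\{0\}$, fix $p_0\in\Sigma$ and the holonomy maps of a standard set of generators of $\pi_1(\Sigma,p_0)$. For small $c>0$, a leaf through $(p_0,z)$ with $|z|\leq c$ is a graph exactly when these maps fix $z$. The union $S$ of these graphs is compact. Consider any leaf meeting $\{p_0\}\times[0,c]$, and let $(p_0,z_*)$ be the lowest point of its closure in this segment. No generator, and no inverse of a generator, can decrease $z_*$. Hence they all fix $z_*$, and $(p_0,z_*)\in S$. The same applies to $[-c,0]$, so \eqref{accumulate} holds for a small neighbourhood $W$ of $(p_0,0)$.

The closure of every leaf contains a minimal set, so every leaf meets some $W$. By compactness of $\cL(\xi)$, finitely many sets $W_1,\dots,W_k$ suffice. We now remove in turn the leaves which remain in $S_1,\dots,S_k$. This is possible because non-trivial linear holonomy and transversality to the fibres persist under small improvements. We get an improvement $\xi'$, as close to $\xi$ as we like, such that $\cL(\xi')$ is a closed union of leaves of $\xi$ missing every $S_i$. By \eqref{accumulate} it is empty, and Proposition \ref{transitive} applies.

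Finally, suppose that $\xi$ is a foliation without holonomy with all leaves dense. The action in (F4) then has dense orbits, so $\pi_1(M)$ is not cyclic. By Theorem \ref{fibration}, $\xi$ is a $C^\infty$ limit of fibrations, whose fibres therefore have positive genus. The first part of the proof applies to each of them.
\end{proof}

We construct the perturbation in Section \ref{sec:pert}. Proposition \ref{linear} and Theorem \ref{compact} are proved in Sections \ref{sec:finite} and \ref{sec:flat}. Theorems \ref{fibration} and \ref{circle} are proved in Sections \ref{sec:comm} and \ref{sec:nohol}, independently of the rest.

\section{The perturbation}\label{sec:pert}

\subsection{Transport along arcs}

\begin{proof}[Proof of Proposition \ref{transitive}]
Let $Z=\{\eta\wedge d\eta=0\}$, and write $\langle\eta,\beta\rangle=\eta\wedge d\beta+\beta\wedge d\eta$. Call a point $p$ \emph{good} if $p\notin Z$, or if there is a 1-form $\beta$ with $\langle\eta,\beta\rangle\geq0$ on $Z$ and $\langle\eta,\beta\rangle>0$ at $p$.

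Suppose that a short orbit segment of a vector field tangent to $\xi$ joins $p$ to a good point $p'$. In a flow box around the segment we may write $X=\partial_x$ and $\eta=c\,(dz-B\,dy)$, so that $h=\partial_xB$. For $\beta=-cv\,dy$, the form $\langle\eta,\beta\rangle$ is $\partial_xv$ times a positive volume form. Choose $v$ with compact support, with $\partial_xv>0$ at $p$, and with $\partial_xv\geq0$ outside a small neighbourhood of $p'$. If $p'\in Z$, add to $\beta$ a large multiple of the form associated with $p'$. This shows that $p$ is good.

Since $\cL(\xi)=\emptyset$, every point is good. A finite sum gives $\beta$ with $\langle\eta,\beta\rangle>0$ on $Z$. Then $\eta+t\beta$ is a positive contact form for all small $t>0$.
\end{proof}

\subsection{Transport around a cross}

In the torus $(\R/4\Z)^2$, with coordinates $(x,y)$, let
\[
\cA_1=\{|y|\leq1\},\qquad \cA_2=\{|x|\leq1\},\qquad Q=\cA_1\cap\cA_2 .
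\]
We call $\cA_1\cup\cA_2$ the \emph{cross}. In an oriented surface, two simple closed curves meeting transversally at one point have a neighbourhood of this form. Suppose that the product of the cross and an interval is embedded in $M$, and that $\xi$ has the frame \eqref{frame} there. Fix a smooth function $\chi$ on $\R/4\Z$ with integral $1$, positive on $(-1,1)$ and zero elsewhere. Put $t(x)=\int_{-1}^x\chi$ for $-1\leq x\leq3$.

We identify a function $b(z)$ with the vector field $b\,\partial_z$. Thus $[a,b]=ab'-ba'$, and for a local diffeomorphism $f$ we write
\[
\Delta_fb=f^*b-b=\frac{b\circ f}{f'}-b .
\]
For $|y|\leq1$ and $-1\leq x\leq3$, let $P_{x,y}$ be the transport along $X$ from the fibre over $(-1,y)$ to the fibre over $(x,y)$. Then $f_y=P_{3,y}$ is the holonomy around $\cA_1$. Let $b$ have compact support, near leaves where these maps are defined. Over $\cA_1$ put
\[
V=(P_{x,y})_*\bigl(b+t(x)\Delta_{f_y}b\bigr),\qquad V_1=(P_{x,y})_*\Delta_{f_y}b .
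\]
For $1\leq x\leq 3$ the field $V$ is invariant under the flow of $X$, and at $x=3$ it equals $(f_y)_*f_y^*b=b$. So it closes up smoothly, and
\[
[X,V]=\chi(x)V_1 .
\]
Exchanging $x$ and $y$, we obtain holonomies $g_x$ around $\cA_2$. From a function $a(z)$ we obtain fields $U$ and $U_1$ over $\cA_2$ with $[Y,U]=\chi(y)U_1$.

Let $\xi'$ be spanned by
\[
X'=X+\chi(x)U,\qquad Y'=Y+\chi(y)V
\]
over the cross, and equal to $\xi$ elsewhere. It is smooth, and it tends to $\xi$ in $C^r$ when $a,b\to0$ in $C^r$ with supports in a fixed compact set. Since $U$ and $V$ are multiples of $\partial_z$,
\begin{equation}\label{E}
[X',Y']=\bigl(h+\chi(x)\chi(y)E\bigr)\partial_z,\qquad E:=V_1-U_1+[U,V].
\end{equation}
When $a=0$ the construction uses only the annulus $\cA_1$.

\begin{lem}\label{improve}
Suppose that over $Q$ we have $E\geq0$, and $E>0$ wherever $U$ or $V$ is non-zero. Then $\xi'$ is an improvement of $\xi$. It is contact at every point over the interior of $Q$ where $E>0$.
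\end{lem}

\begin{proof}
By \eqref{E}, we only need to join each point where $\xi'\neq\xi$ to the contact region of $\xi'$. Suppose for instance that $\chi(y)V\neq0$ at the point. If $|x|<1$, the point is already in the contact region. Otherwise follow $X'$ forwards. Until we enter the interior of $Q$ we have $X'=X$ and $[X,V]=0$. So we enter it with $V\neq0$, and there $E>0$.
\end{proof}

\section{Leaves of finite order}\label{sec:finite}

Near a compact piece of a leaf, choose product coordinates in which the leaf is $\{z=0\}$. Then $\xi=\ker(dz-\omega)$, where $\omega=A\,dx+B\,dy$ is a 1-form on the leaf depending on $z$, and
\[
h\,dx\wedge dy=d\omega+\omega\wedge\partial_z\omega .
\]
Here $d$ is the differential along the leaf. If $\omega=z^k\omega_k+O(z^{k+1})$, the right hand side is $z^kd\omega_k+O(z^{k+1})$. For $k=1$, the inequality $h\geq0$ for both signs of $z$ gives $d\omega_1=0$. The linear holonomy of a loop is $\exp\int\omega_1$, so it depends only on the homology class of the loop.

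If the leaf is compact, then $\omega_k$ is closed for any value of $k$, by Stokes' formula and the inequality $d\omega_k\geq0$. If $\omega_k=dF$, we can increase $k$ by using the new coordinate $ze^{-F}$ when $k=1$, or $z-z^kF$ when $k\geq2$.

\begin{defn}
A compact leaf has \emph{finite order} $k$ if this process stops with $\omega_k$ closed and not exact. Otherwise it is \emph{flat}.
\end{defn}

Along a flat leaf, $h$ vanishes to infinite order and all holonomy maps are infinitely tangent to the identity. For a leaf of order $k\geq2$, the holonomy of a loop is $z+(\int\omega_k)z^k+O(z^{k+1})$. So a leaf of finite order has a holonomy map with an isolated fixed point, and it is isolated among the leaves which are graphs over it.

\begin{prop}\label{finite}
A compact leaf of finite order can be removed.
\end{prop}

\begin{proof}[Proof of Propositions \ref{linear} and \ref{finite}]
In the case of Proposition \ref{linear} put $k=1$. The first homology group of a surface is generated by simple closed curves, so there is such a curve on which $\omega_k$ has positive integral. Take it as the core of $\cA_1$. Then
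\[
f_y(z)=z+p_1z^k+O(z^{k+1}),\qquad p_1>0,
\]
with $p_1$ independent of $y$.

Let $e=0$ if $k$ is odd and $e=1$ if $k$ is even. Let $\rho\geq0$ be an even bump function with small support, equal to $1$ near $0$ and non-increasing in $|z|$. Put $b_0=-z^e\rho$. Then
\[
\Delta_{f_y}b_0=z^e\bigl(\rho-\Theta\cdot\rho\circ f_y\bigr),\qquad \Theta:=\frac{(f_y/z)^e}{f_y'} .
\]
If $k=1$ then $\Theta<1$. If $k\geq2$ then $\Theta=1-(k-e)p_1z^{k-1}+O(z^k)$. For small $z\neq0$ there are two cases.
\begin{itemize}
\item If $k$ is odd or $z>0$, then $z^e>0$, $|f_y(z)|>|z|$ and $\Theta<1$.
\item If $k$ is even and $z<0$, then $z^e<0$, $|f_y(z)|<|z|$ and $\Theta>1$.
\end{itemize}
In both cases $\Delta_{f_y}b_0\geq0$, with strict inequality wherever $b_0$ or $f_y^*b_0$ is non-zero. If $k=1$ the inequality is also strict at $z=0$. Lemma \ref{improve}, with $a=0$ and $b=\epsilon b_0$, then completes the proof.

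Let $k\geq2$. The leaf is compact and the core of $\cA_1$ does not separate it, so we can complete $\cA_1$ to a cross. We have $g_x(z)=z+p_2z^k+O(z^{k+1})$ for some $p_2\in\R$, and all transport maps are tangent to the identity at $z=0$. Let $V^0,V_1^0$ be the fields constructed from $b_0$. By the computation above, there are $c,z_1>0$ such that
\[
V_1^0\geq c|z|^k\qquad\text{on } Q\times[-z_1,z_1].
\]
Choose a function $\varphi$ which near $0$ equals $z$ if $k$ is odd, and equals $-1$ if $k$ is even. Let $U^1,U^1_1,V^1,V^1_1$ be the fields constructed from $a=p_1\varphi$ and $b=p_2\varphi$. We take the support of $\varphi$ so small that over $Q$ these fields vanish for $|z|\geq z_1$. Now use
\[
a=\mu p_1\varphi,\qquad b=\epsilon b_0+\mu p_2\varphi,\qquad 0<\mu\ll\epsilon .
\]
Then
\[
E=\epsilon V_1^0+\mu(V_1^1-U_1^1)+\epsilon\mu[U^1,V^0]+\mu^2[U^1,V^1].
\]
If $k$ is odd, both $V_1^1$ and $U_1^1$ are $O(z^k)$, while $V^0=-1+O(z)$ and $U^1=p_1z+O(z^2)$. If $k$ is even, both $V_1^1$ and $U_1^1$ equal $kp_1p_2z^{k-1}+O(z^k)$, while $V^0=-z+O(z^2)$ and $U^1=-p_1+O(z)$. In either case
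\[
V_1^1-U_1^1=O(z^k),\qquad [U^1,V^0]=p_1+O(z).
\]
So on a fixed neighbourhood of $z=0$, and for $\mu/\epsilon$ small,
\[
E\geq(c\epsilon-C\mu)|z|^k+\mu(p_1\epsilon/2-C\mu)>0 .
\]
On the rest of $[-z_1,z_1]$ the term $\epsilon V_1^0$ dominates. For $|z|\geq z_1$ we have $U=0$, $V=\epsilon V^0$ and $E=\epsilon V_1^0$, which is non-negative, and positive wherever $V\neq0$. Lemma \ref{improve} gives an improvement which is contact at a point of the leaf. It tends to $\xi$ in $C^\infty$ as $\epsilon\to0$.
\end{proof}

\section{Flat leaves}\label{sec:flat}

In this section we prove the following special case of Theorem \ref{compact}.

\begin{prop}\label{flat}
Theorem \ref{compact} holds if all the leaves in $S$ are flat.
\end{prop}

\begin{proof}[Proof of Theorem \ref{compact} assuming Proposition \ref{flat}]
Leaves of finite order are isolated in $S$, so the flat leaves form a compact subset. Remove it. What remains of $S$ is compact and consists of isolated leaves, hence of finitely many. We remove them one at a time, by Proposition \ref{finite} or Proposition \ref{flat}, according to their type at that stage.
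\end{proof}

We will deduce Proposition \ref{flat} from a statement in one variable.

\begin{prop}\label{onedim}
Let $K\subset(-1,1)$ be compact. Let $f,g$ be smooth increasing embeddings of a neighbourhood of $K$ into $\R$, infinitely tangent to the identity at every point of $K$. For every $r$ there are smooth functions $a,b$, arbitrarily $C^r$ small and supported arbitrarily close to $K$, with the following property. For all $t_1,t_2\in[0,1]$, the function
\begin{equation}\label{Eone}
E=\Delta_fb-\Delta_ga+[\,a+t_2\Delta_ga,\ b+t_1\Delta_fb\,]
\end{equation}
is non-negative, and it is positive on $K$ and wherever $a+t_2\Delta_ga$ or $b+t_1\Delta_fb$ is non-zero.
\end{prop}

\begin{proof}[Proof of Proposition \ref{flat} assuming Proposition \ref{onedim}]
Embed in $\Sigma$ the enlarged cross $\{|y|\leq3/2\}\cup\{|x|\leq3/2\}$. We first make $\xi$ integrable near $S$ over the cross itself.

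Over $\{|y|\leq3/2\}$ and near $S$, choose the fibre coordinate so that $Y=\partial_y$. Then $h=-\partial_yA$, and $S$ is given by $(x,z)\in\widehat K$ for a compact set $\widehat K$. Let $\pi$ be a smooth non-decreasing map of $[-3/2,3/2]$ to itself, equal to $0$ on $[-1,1]$ and to the identity near the endpoints. Let $\psi(x,z)\in[0,1]$ equal $1$ near $\widehat K$ and be supported in its $\epsilon$-neighbourhood, with derivatives of order $j$ bounded by $C_j\epsilon^{-j}$. Replace $A$ by
\[
A+\psi\cdot\bigl(A(x,\pi(y),z)-A(x,y,z)\bigr).
\]
The difference in parentheses is an integral of $h$, so it vanishes to infinite order on $S$. Hence the perturbation tends to $0$ in $C^\infty$ as $\epsilon\to0$, and the leaves in $S$ remain flat leaves. The function $h$ becomes
\begin{equation}\label{newh}
(1-\psi)\,h(x,y,z)+\psi\,\pi'(y)\,h(x,\pi(y),z)\geq0,
\end{equation}
which vanishes near $S$ over $\cA_1$.

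This is an improvement. Indeed, if $A$ has changed at a point, then $h$ has positive integral on the $y$-segment through that point. This integral has not changed, and the segment is still horizontal.

Repeat the operation with $x$ and $y$ exchanged. By the analogue of \eqref{newh}, the new bracket at a point is a combination of the old brackets at two points of the same orbit of $X$. So it still vanishes near $S$ over $\cA_1$, and it now vanishes near $S$ over $\cA_2$ too.

We can therefore choose the fibre coordinate so that $X=\partial_x$ and $Y=\partial_y$ near $S$ over $Q$. There $S$ has the form $Q\times K$. Near $K$ the holonomies $f_y=f$ and $g_x=g$ do not depend on $x$ and $y$, and they are infinitely tangent to the identity on $K$. Over $Q$ we have $U=a+t(y)\Delta_ga$ and $V=b+t(x)\Delta_fb$, so \eqref{E} becomes \eqref{Eone}. Proposition \ref{onedim} and Lemma \ref{improve} complete the proof.
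\end{proof}

It remains to prove Proposition \ref{onedim}. We regard
\[
\gamma=(f-\id,\ g-\id)\qquad\text{and}\qquad w=(a,b)
\]
as curves in $\R^2=\mathbb C$, and write $\wedge$ for the determinant. The next lemma says that, to leading order, $E$ is the gain in angular momentum when $\gamma$ is replaced by $\gamma+w$.

\begin{lem}\label{expansion}
Suppose that $|\gamma^{(j)}|$ and $|w^{(j)}|$ are at most $C_0mD^{-j}$ on $[z-D/2,z+D/2]$, for $j=0,1,2$. If $m/D$ is small enough, then at $z$
\[
E=w\wedge w'+\gamma\wedge w'+w\wedge\gamma'+O(m^3/D^2).
\]
The constants depend only on $C_0$.
\end{lem}

\begin{proof}
Taylor's formula gives $\Delta_fb=\gamma_1b'-\gamma_1'b+O(m^3/D^2)$, which is $O(m^2/D)$. Also
\[
(\Delta_fb)'=b'\circ f-b'-(b\circ f)f''/(f')^2=O(m^2/D^2).
\]
The same estimates hold for $\Delta_ga$. Substitute them into \eqref{Eone}.
\end{proof}

We will take for $w$ a spiral which is much larger than $\gamma$. The difficulty is to stop the spiral. We do so at a point, and on a scale, where $\gamma$ is almost constant.

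\begin{proof}[Proof of Proposition \ref{onedim}]
Fix $N=\max(r+1,3)$ and small constants $\kappa,\nu>0$. Below, $C$ depends only on $N$. Let $O\subset(-1,1)$ be a small open neighbourhood of $K$ on which $|\gamma^{(N)}|\leq\nu\kappa$. Only finitely many components of $O$ meet $K$, and we treat them separately. So assume that $O$ is an interval.

\medskip\noindent\emph{Step 1: the endpoints.} We choose an interval $I=[z_-,z_+]\subset O$ containing $K$ in its interior, and two scales $\ell_\pm\geq0$. They may depend on a parameter $n\to\infty$, and we pass to subsequences freely. Let $q=\min K$.

If $\gamma$ vanishes on an open subinterval of $O$ to the left of $q$, take $z_-$ in that subinterval and put $\ell_-=0$. We call such an endpoint \emph{trivial}.

Otherwise, let $z_-$ be a point where $|\gamma|$ attains its maximum $u>0$ on $[q-1/n,q]$. Define $\ell=\ell_-$ by $u=\kappa\ell^N$. Since $\gamma$ is flat at $q$, we have $\ell=o(q-z_-)$. Consider
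\[
\Gamma(s)=u^{-1}\gamma(z_-+\ell s).
\]
Its $N$-th derivative is $\kappa^{-1}\gamma^{(N)}(z_-+\ell s)$, which tends to $0$ on bounded sets. Moreover $|\Gamma(0)|=1$, and $|\Gamma|\leq1$ on $[0,(q-z_-)/\ell]$. So a subsequence converges in $C^N_{\rm loc}(\R)$ to a polynomial which is bounded on $[0,\infty)$. Such a polynomial is constant:
\begin{equation}\label{constant}
\Gamma\to p=(p_1,p_2),\qquad |p|=1 .
\end{equation}

Choose $z_+$ and $\ell_+$ in the same way to the right of $\max K$. In all cases $\ell_\pm=o(|I|)$, and $|\gamma^{(j)}(z_\pm)|\leq\kappa\ell_\pm^{N-j}$ for $j<N$ and large $n$. By Taylor's formula, at a point of $I$ at distance $D>\ell_\pm$ from $z_\pm$ we have
\begin{equation}\label{taylor}
|\gamma^{(j)}|\leq C\,(\nu+\ell_\pm/D)\,\kappa D^{N-j},\qquad j=0,1,2 .
\end{equation}

\medskip\noindent\emph{Step 2: the spiral.} On the interior of $I$ put
\[
d(z)=\frac{(z-z_-)(z_+-z)}{|I|},\qquad \theta(z)=\log\frac{z-z_-}{z_+-z},\qquad w_0=\kappa\,d^Ne^{i\theta}.
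\]
Let $D$ be the distance from $z$ to the nearest endpoint, and let $\ell$ be the scale at that endpoint. Then $D/2\leq d\leq D$ and $\theta'=1/d$, so
\[
w_0\wedge w_0'=\kappa^2d^{2N-1},\qquad |w_0^{(j)}|\leq C\kappa D^{N-j}\quad(j\leq N).
\]
Let $R$ be large and suppose that $D\geq R\ell$. By \eqref{taylor} and Lemma \ref{expansion} with $m=\kappa D^N$, the choice $w=w_0$ gives
\begin{equation}\label{interior}
E\geq\bigl(2^{1-2N}-C(\nu+R^{-1}+\kappa)\bigr)\kappa^2D^{2N-1}>0,
\end{equation}
provided that $\nu$, $R^{-1}$ and $\kappa$ are small in terms of $N$.

\medskip\noindent\emph{Step 3: stopping the spiral.} We modify $w_0$ near $z_-$. The endpoint $z_+$ reduces to this one by reflecting $z$ and exchanging the two coordinates of $\R^2$. Each of these operations changes the sign of $E$, and together they preserve the form of $w_0$ up to a constant phase.

If $z_-$ is trivial, multiply $w_0$ by $\sigma((z-z_-)/\epsilon)$. Here $\sigma$ is smooth, zero on $(-\infty,0]$, positive on $(0,\infty)$ and equal to $1$ on $[1,\infty)$. The product is smooth. For small $\epsilon$ the modification is $C^r$ small and takes place where $f=g=\id$. There $E=\sigma^2\,w_0\wedge w_0'$, which is positive for $z>z_-$.

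Suppose that $z_-$ is not trivial, and use the coordinate $s=(z-z_-)/\ell$. Along a subsequence, $\log(\ell/|I|)$ converges modulo $2\pi$ to some $\theta_0$. Then
\[
w_0/u\to W_0(s):=s^Ne^{i(\theta_0+\log s)}\qquad\text{in } C^\infty_{\rm loc}(0,\infty).
\]
Choose a smooth curve $W:\R\to\R^2$ and a number $R_1\geq R$ such that:
\begin{enumerate}
\item[(i)] $W=0$ for $s\leq0$, and $W=W_0$ for $s\geq R_1$;
\item[(ii)] for $0<s\leq1$, $W=(0,\operatorname{sgn}(p_1)e^{-1/s})$ if $p_1\neq0$, and $W=(-p_2e^{-1/s},0)$ if $p_1=0$;
\item[(iii)] $(p+W)\wedge W'>0$ for all $s>0$.
\end{enumerate}
Condition (iii) says that $p+W$ avoids the origin and that its argument has positive derivative. It holds for the curve in (ii). It also holds for $W_0$ when $s$ is large, and the argument of $p+W_0$ tends to infinity. So $W$ is obtained by interpolating the modulus and the argument of $p+W$.

Put $w=uW$ for $s\leq R_1$ and $w=w_0$ for $s\geq R_1+1$, and interpolate with a fixed cut-off function in between. Then $w/u\to W$ in $C^\infty_{\rm loc}(\R)$. We check the sign of $E$ in three ranges.

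For $s\geq2R_1+2$, and away from the other endpoint, \eqref{interior} applies.

For $1/2\leq s\leq2R_1+2$, apply Lemma \ref{expansion} with $m=u$ and $D=\ell$. Since $u/\ell\to0$, \eqref{constant} gives
\[
\ell u^{-2}E\to(p+W)\wedge W'>0
\]
uniformly.

For $s\leq1/2$ we use the exact formula. Suppose that $p_1\neq0$. Then $a$ and $\Delta_ga$ vanish, so $E=\Delta_fb$. Put $\epsilon=u/\ell$. By \eqref{constant}, on $[-1,1]$ and in the coordinate $s$,
\[
f(s)=s+\epsilon p_1+o(\epsilon),\qquad f'(s)=1+o(\epsilon).
\]
On $(0,1]$ the derivative of $\log|b|$ is $s^{-2}\geq1$. Hence on $(0,1/2]$ we have $|f^*b|>|b|$ if $p_1>0$, and $|f^*b|<|b|$ if $p_1<0$. Since $b$ has the sign of $p_1$, in both cases $E>0$. For $s\leq0$ we have $b=0$ and $E=f^*b$. This is non-negative if $p_1>0$ and zero if $p_1<0$. In particular it is positive wherever $b+t_1\Delta_fb\neq0$. If $p_1=0$, the same argument applies to $E=-\Delta_ga$.

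\medskip
For large $n$ we have thus obtained $E>0$ on the interior of $I$, together with the required property outside it. Near a non-trivial endpoint, the derivatives of $w$ of order $j\leq r$ are $O(\kappa\ell^{N-j})$, which tends to $0$. Hence $\|w\|_{C^r}\leq C\kappa$ for large $n$, and $\kappa$ is arbitrarily small.
\end{proof}

\section{Commuting diffeomorphisms}\label{sec:comm}

Both Theorem \ref{fibration} and Theorem \ref{circle} follow from the next proposition. We say that actions on $\R$ converge if the diffeomorphisms associated with each group element converge in $C^\infty$ on compact sets.

\begin{prop}\label{actions}
Every free action of $\Lambda=\Z^{d+1}$ on $\R$ by smooth increasing diffeomorphisms is a limit of actions which are smoothly conjugate to actions by translations.
\end{prop}

After a smooth conjugacy we may assume that $\Lambda$ has a basis $T,f_1,\dots,f_d$ with $T(x)=x+1$. This settles the case $d=0$, so let $d\geq1$. All elements of $\Lambda$ are lifts of circle diffeomorphisms. The translation number $\tau:\Lambda\to\R$ is a homomorphism, and it is injective because the action is free. Thus the numbers $\alpha_i=\tau(f_i)$ are irrational, and we may assume that they lie in $(0,1)$.

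Suppose that there are $c,\sigma>0$ such that
\begin{equation}\label{dioph}
\max_i\operatorname{dist}(q\alpha_i,\Z)\geq cq^{-\sigma}\qquad\text{for all integers } q\geq1 .
\end{equation}
Then the action is itself smoothly conjugate to translations. This is the theorem of Herman and Yoccoz \cite{Her,Yoc} for $d=1$, and of Fayad and Khanin \cite{FK} for $d\geq2$. From now on we assume that \eqref{dioph} fails.

We will find a subgroup of rank $d$ whose generators are extremely close to translations in a suitable coordinate. We will then replace them by rational translations, and average the remaining generator. A related reduction to flows and cyclic groups is used for actions on the interval by Bonatti and Eynard-Bontemps \cite{BE}.

\subsection{Growth of derivatives}

The following estimate is of a familiar kind, compare \cite{Yoc,PS,Wat}. We give a proof of the form we need.

\begin{lem}\label{growth}
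For every $j\geq1$ there is $C_j$ such that every $G\in\Lambda$ of word length at most $L$, where $L\geq2$, satisfies $|D^jG|\leq L^{C_j}$ on $\R$.
\end{lem}

\begin{proof}
Let $f$ be one of the $f_i$. Let $p_n/q_n$ be the convergents of $\tau(f)$, with $(p_{-1},q_{-1})=(1,0)$, and let $a_n$ be its partial quotients. Put $F_n=f^{q_n}-p_n$, let $I_n(x)$ be the interval with endpoints $x$ and $F_n(x)$, and let $m_n(x)$ be its length. We use three facts from Denjoy theory \cite{Her}, with constants depending only on $f$.
\begin{enumerate}
\item[(a)] The intervals $f^k(I_n(x))$, $0\leq k<q_{n+1}$, have disjoint interiors modulo $1$. Hence $f^k$ has bounded distortion on $I_n(x)$ for $0\leq k\leq q_{n+1}$.
\item[(b)] $C^{-1}\leq DF_n\leq C$.
\item[(c)] For $0\leq b\leq a_{n+1}$, the point $F_n^b(x)$ lies in the interval $J(x)$ with endpoints $x$ and $F_{n-1}^{-1}(x)$.
\end{enumerate}
Fix $x$ and $n\geq0$, and put $\lambda=m_{n-1}(x)$. By (b) and (c), on a $c\lambda$-neighbourhood of $J(x)$ the function $m_{n-1}$ is comparable to $\lambda$, and $m_n\leq C\lambda$. By (a), on this neighbourhood
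\[
|m_n''|\leq C\sum_{0\leq k<q_n}Df^k\leq C/\lambda .
\]
Since $m_n>0$, Taylor's formula with a step of size $c'\sqrt{\lambda m_n}$ gives $|m_n'|\leq C\sqrt{m_n/\lambda}$ on $J(x)$. So $\sqrt{m_n/\lambda}$ is $C/\lambda$-Lipschitz there.

Put $y_b=\sqrt{m_n(F_n^b(x))/\lambda}$. For $0\leq b<a_{n+1}$ we get $|y_{b+1}-y_b|\leq Cy_b^2$. By (b), $y_{b+1}$ and $y_b$ are comparable, so $|y_{b+1}^{-1}-y_b^{-1}|\leq C$. Since $y_b\leq C$, this gives $y_b/y_0\leq1+Cb$. By (a),
\[
DF_n^b(x)\leq C(y_b/y_0)^2\leq Cb^2\qquad\text{for }1\leq b\leq a_{n+1}.
\]
Every $k\geq1$ can be written as $\sum_{n=0}^sb_nq_n$ with $0\leq b_n\leq a_{n+1}$ and $b_s\geq1$. Here $s\leq2\log_2k+1$ and $b_sa_1\cdots a_s\leq b_sq_s\leq k$. Hence $Df^k\leq C^{s+1}k^2$, which is bounded by a polynomial in $k$. The same holds for $f^{-1}$, and the case $j=1$ follows because $\Lambda$ is abelian.

If $G=g_L\cdots g_1$ is a word in the generators and their inverses, then $\log DG=\sum_i(\log Dg_i)\circ g_{i-1}\cdots g_1$. Differentiating this identity gives the lemma by induction on $j$.
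\end{proof}

\subsection{A new basis}

Since \eqref{dioph} fails, there is a sequence of primitive integer vectors $(q,p_1,\dots,p_d)$, indexed by $n$, with
\[
q\to\infty,\qquad \max_i|q\alpha_i-p_i|\leq q^{-n}.
\]
Everything below depends on $n$, and estimates are for large $n$. Define a surjective homomorphism $\pi:\Lambda\to\Z$ by $\pi(T)=q$ and $\pi(f_i)=p_i$. Euclid's algorithm, applied to two coordinates at a time, gives a basis $H,G_1,\dots,G_d$ of $\Lambda$ with $\pi(H)=1$ and $\pi(G_i)=0$. The change of basis and its inverse have entries at most $q^C$. It follows that $0<|\tau(G_i)|\leq q^{C-n}$. After taking inverses and reordering, we may assume that
\[
0<\tau(G_i)\leq\tau(G_1)=:\delta .
\]
Write $F=G_1$. Since the action is free, $\id<G_i\leq F$. Also $q=\delta^{-o(1)}$, so Lemma \ref{growth} gives
\begin{equation}\label{subpoly}
|D^jG_i|\leq\delta^{-o(1)}\qquad\text{for each } j\geq1 .
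\end{equation}

\begin{defn}
A sequence of numbers is \emph{negligible} if it is $O(\delta^m)$ for every $m$. A sequence of increasing diffeomorphisms of $\R$ is \emph{tame} if, for all $A,j\geq0$, there is $C$ such that the $j$-th derivatives of the maps and of their inverses are at most $\delta^{-C}$ in absolute value on $[-\delta^{-A},\delta^{-A}]$. For tame sequences we write $G\approx G'$ if the supremum of $|G-G'|$ on each such interval is negligible.
\end{defn}

Tame sequences form a group, and the relation $\approx$ is compatible with composition and inversion. If $G\approx G'$, then every derivative of $G-G'$ is negligible too, by the interpolation inequalities on unit intervals. By Lemma \ref{growth}, elements of $\Lambda$ whose word length is bounded by a fixed power of $1/\delta$ are uniformly tame. Write $R_\lambda(t)=t+\lambda$.

\begin{lem}\label{straighten}
There are a tame sequence $\Phi$ and numbers $\lambda_i\in[0,1]$, with $\lambda_1=1$, such that
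\[
\Phi^{-1}F\Phi=R_1,\qquad \Phi^{-1}G_i\Phi\approx R_{\lambda_i}.
\]
\end{lem}

\begin{proof}
Choose $x_0\in[0,1]$ with $F(x_0)=x_0+\delta$. Put $\epsilon=\delta^{1/3}$. For $G=G_i$, define
\[
\widetilde G(s)=\delta^{-1}\bigl(G(x_0+\delta s)-x_0\bigr).
\]
A non-negative function $v$ on $\R$ satisfies $|v'|^2\leq2v\sup|v''|$. Applied to $G-\id$, this gives $|DG(x_0)-1|\leq\delta^{1/2-o(1)}$. Together with \eqref{subpoly} we obtain
\begin{equation}\label{slow}
D^j(\widetilde G-\id)=O(\epsilon^j)\qquad\text{for all } j\geq0 .
\end{equation}
Here and in the rest of this proof, estimates hold on each fixed bounded interval.

Put $u_1=\widetilde F-\id$ and
\[
u_{k+1}=u_k\circ\widetilde F-u_k=u_1\int_0^1u_k'\circ(\id+tu_1)\,dt .
\]
By \eqref{slow} and induction, $D^ju_k=O(\epsilon^{k-1+j})$. Fix $m\geq1$ and consider the Newton polynomial
\[
\phi_m(t)=\sum_{k=1}^{m+1}\binom tk u_k(0).
\]
It satisfies $\phi_m(k)=\widetilde F^k(0)$ for $k=0,\dots,m+1$. Since $u_1(0)=1$, the map $\phi=\phi_m$ satisfies
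\begin{equation}\label{class}
\phi(0)=O(1),\qquad D\phi=1+O(\epsilon),\qquad D^j\phi=O(\epsilon^{j-1})\quad(j\geq2).
\end{equation}
So do the maps $\widetilde G$, and \eqref{class} is preserved by composition and by local inversion. The function $\widetilde F(\phi_m(t))-\phi_m(t+1)$ vanishes at $t=0,\dots,m$, and its derivatives of order greater than $m$ are $O(\epsilon^m)$. By Rolle's theorem,
\begin{equation}\label{almost}
\widetilde F(\phi_m(t))-\phi_m(t+1)=O(\epsilon^m)\qquad\text{with all derivatives.}
\end{equation}

Let $v=\phi_m^{-1}\widetilde G\phi_m-\id$. By \eqref{class}, $v=P+O(\epsilon^m)$ for a polynomial $P$ of degree at most $m$. Since $\widetilde G$ commutes with $\widetilde F$, \eqref{almost} gives $P(t+1)-P(t)=O(\epsilon^m)$. The difference operator is injective on the finite dimensional space of such polynomials modulo constants. Hence $v$ is constant up to $O(\epsilon^m)$.

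On $[0,1]$, use a fixed cut-off function to interpolate between $\phi_m(t)$ near $0$ and $\widetilde F(\phi_m(t-1))$ near $1$. Extend the result by $\phi(t+1)=\widetilde F(\phi(t))$. Since $\widetilde F$ has no fixed point, $\phi$ is a smooth diffeomorphism of $\R$. By \eqref{almost}, $\phi-\phi_m=O(\epsilon^m)$. The function $\phi^{-1}\widetilde G_i\phi-\id$ is periodic, so it is within $O(\epsilon^m)$ of its value $\lambda_i\in[0,1]$ at $0$, uniformly on $\R$.

Now let $m$ tend to infinity with $n$, so slowly that these errors are negligible and that $\phi\to\id$ in $C^\infty([0,1])$. Put $\Phi=x_0+\delta\phi$. We have $\Phi(t+k)=F^k(\Phi(t))$ and $|F^k(x)-x-k\delta|<1$ for all $k\in\Z$. By Lemma \ref{growth}, $\Phi$ is tame.
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Proposition \ref{actions}]
Write $\widehat G=\Phi^{-1}G\Phi$ for $G\in\Lambda$. The tame map $\widehat H$ has the form $\id+\psi$, with $\psi$ of period $1$. It commutes with $\widehat G_i\approx R_{\lambda_i}$, so there is a negligible $\nu>0$ such that
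\[
|\psi(t+\lambda_i)-\psi(t)|\leq\nu\qquad\text{for all $t$ and $i$.}
\]
Let $N=\lceil\nu^{-1/(d+1)}\rceil$. By Dirichlet's theorem there are rationals $\lambda_i'$, with a common denominator $b\leq N^d$, such that $|\lambda_i-\lambda_i'|\leq1/(bN)$. In particular $\lambda_1'=1$. Let $\Gamma\subset\R$ be the discrete group which they generate. Modulo $\Z$, every $\lambda\in\Gamma$ has the form $\sum k_i\lambda_i'$ with $0\leq k_i<b$. Hence
\[
|\psi(t+\lambda)-\psi(t)|\leq dN^d\nu+dN^{-1}\sup|\psi'|,
\]
which is negligible.

Let $\bar\psi$ be the average of the translates of $\psi$ by $\Gamma/\Z$. For a negligible constant $c$, put
\[
\widehat H'=\id+\bar\psi+c .
\]
Averaging preserves the bounds on the derivatives of $\widehat H$, including the lower bound on the first one. So $\widehat H'$ is a tame diffeomorphism, $\widehat H'\approx\widehat H$, and $\widehat H'$ commutes with the translations in $\Gamma$.

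The translation number $\tau(H)/\delta$ of $\widehat H$ is irrational. Therefore any lift of a circle diffeomorphism which is everywhere larger, or everywhere smaller, than $\widehat H$ has a different translation number. By continuity, we can choose a negligible $c$ for which $\widehat H'$ has Diophantine translation number. By the theorem of Herman and Yoccoz on the circle $\R/\Gamma$, the commuting maps $\widehat H',R_{\lambda_1'},\dots,R_{\lambda_d'}$ are then simultaneously smoothly conjugate to translations. Define a new action of $\Lambda$ by
\[
H\mapsto\Phi\widehat H'\Phi^{-1},\qquad G_i\mapsto\Phi R_{\lambda_i'}\Phi^{-1}.
\]
It remains to compare it with the given action on the original basis.

Let $f$ be one of $T,f_1,\dots,f_d$. Then $f=H^k\prod G_i^{k_i}$, where $k=\pi(f)>0$ and $k,|k_i|\leq q^C\leq1/\delta$. The map $\prod\widehat G_i^{k_i}$ is tame. Translations are isometries, so the errors simply add up, and
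\[
\prod\widehat G_i^{k_i}\approx R_{\sum k_i\lambda_i'} .
\]
For the other factor we write
\[
\widehat H^{-k}(\widehat H')^k=e_{k-1}\cdots e_0,\qquad e_j=\widehat H^{-j-1}\widehat H'\widehat H^j .
\]
The maps $\widehat H^j$, $0\leq j\leq k$, are uniformly tame. So the periodic functions $e_j-\id$ are negligible in every $C^r$ norm, uniformly in $j$. There are at most $1/\delta$ of them, so the same holds for $e_{k-1}\cdots e_0-\id$. Thus $(\widehat H')^k$ is tame and $(\widehat H')^k\approx\widehat H^k$.

Conjugating by $\Phi$, we find that the new image $f'$ of $f$ satisfies $f'\approx f$. In particular $f'\to f$ in $C^\infty$ on compact sets.
\end{proof}

\section{Foliations without holonomy and circle actions}\label{sec:nohol}

\begin{proof}[Proof of Theorem \ref{fibration}]
Let $\mathcal D$ be the submersion from the universal cover onto $\R$ given by (F4), and let $\rho$ be the action of the fundamental group $\Pi$ on $\R$. Thus $\mathcal D(gx)=\rho(g)(\mathcal D(x))$. By Proposition \ref{actions}, $\rho$ is a limit of actions $\rho_n$ such that $\Psi_n\rho_n\Psi_n^{-1}$ acts by translations, for some smooth diffeomorphisms $\Psi_n$ of $\R$.

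Choose a smooth compactly supported function $\chi\geq0$ on the universal cover which is positive on a fundamental domain. Define $\mathcal D_n(x)$ as the solution $y$ of
\[
\sum_{g\in\Pi}\chi(gx)\bigl(\rho_n(g)(y)-\mathcal D(gx)\bigr)=0 .
\]
The sum is locally finite, and as a function of $y$ it is an increasing diffeomorphism of $\R$. So $\mathcal D_n$ is well defined and smooth. Reindexing the sum shows that it is $\rho_n$-equivariant. With $\rho$ in place of $\rho_n$ the solution is $\mathcal D(x)$. By the implicit function theorem, $\mathcal D_n\to\mathcal D$ in $C^\infty$ on compact sets.

For large $n$, the form $d(\Psi_n\circ\mathcal D_n)$ therefore descends to a closed non-vanishing 1-form. Its kernel is $\ker d\mathcal D_n$, which tends to $T\mathcal F$ in $C^\infty$. As in \cite{Tis}, adding an arbitrarily $C^\infty$ small closed form makes its periods rational, and it then defines a fibration over the circle.
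\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
The lifts of the $f_i$ and the translation $T$ generate a finitely generated abelian group $\Lambda$ of increasing diffeomorphisms of $\R$. Its orbits are dense by Denjoy's theorem. The set of fixed points of any element is closed and invariant, so the action is free. The group is torsion-free, so Proposition \ref{actions} applies.

Let $T_n\to T$ be the images of $T$ in the approximating actions. On $[0,1]$, use a fixed cut-off function to interpolate between the identity near $0$ and $T_nT^{-1}$ near $1$. Extend the result by $h_nT=T_nh_n$. For large $n$ the map $T_n$ is conjugate to a non-trivial translation, so $h_n$ is a diffeomorphism of $\R$. Also $h_n\to\id$ in $C^\infty$ on compact sets. After conjugation by $h_n$, the approximating actions send $T$ to itself. They therefore descend to actions on the circle, which are smoothly conjugate to rotations and converge to the given one.
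\end{proof}

\end{document}
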